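# The bounded volume classes of Kleinian surface groups span $c_0$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all linear relations among the bounded volume classes of Kleinian surface groups, and the exact seminorm of every linear combination of these classes. We assume neither bounded geometry nor the absence of parabolics.

## 1. Introduction

Let $S$ be a compact connected oriented surface with $\chi(S)<0$, and let $\Gamma=\pi_1S$. Let $\mathcal D(S)$ be the set of discrete faithful representations $\rho:\Gamma\to\mathrm{PSL}_2\mathbb C$ that send the boundary curves, if any, to parabolics. Other parabolics are allowed. The signed volume of geodesic tetrahedra defines a class $\rho^*\mathrm{Vol}\in H^3_b(\Gamma;\mathbb R)$. Let $v_3$ be the volume of the regular ideal tetrahedron.

### Previous results

Soma [So1] proved that $\rho^*\mathrm{Vol}$ vanishes if $\rho$ is geometrically finite and has seminorm $v_3$ otherwise. The strongest further results known to me concern closed $S$.

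* Farre [Fa1] proved that $\|\sum a_i\rho_i^*\mathrm{Vol}\|\ge\epsilon_S\max|a_i|$ for some $\epsilon_S>0$, when the $\rho_i$ have no parabolics and each has an ending lamination shared with no other.
* Farre [Fa2] proved that, without parabolics, a singly degenerate class depends only on the degenerate end invariant. Writing $\omega(\nu_-,\nu_+)$ for the class with end invariants $\nu_\pm$, he also proved
$$\omega(\lambda',\lambda)=\omega(\lambda',X)+\omega(X',\lambda)\qquad(X,X'\in\mathrm{Teich}(S))\tag{1.1}$$
for laminations of *bounded geometry*. This gives all relations among bounded geometry classes.
* For a difference of two classes, work of Soma and of Nakano and Soma identifies $v_3$ as the optimal separating constant (see [So2], [NaS]). If $\rho$ has a degenerate end and no parabolics, and $\|\rho^*\mathrm{Vol}-\rho'^*\mathrm{Vol}\|<v_3$, then $\rho'$ is discrete and faithful and has a bi-Lipschitz copy of that end.

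### New results

Let $\mathcal L(S)$ be the set of minimal geodesic laminations on $S$ other than closed curves. Each $\lambda\in\mathcal L(S)$ fills a connected essential subsurface $Y(\lambda)$. Put $n_\rho(\lambda)=1$ if $\lambda$ is the ending lamination of a top end of $\rho$, $n_\rho(\lambda)=-1$ if it is that of a bottom end, and $n_\rho(\lambda)=0$ otherwise.

**Main Theorem.** *There are unique classes $e(\lambda)\in H_b^3(\Gamma;\mathbb R)$, $\lambda\in\mathcal L(S)$, such that*
$$\rho^*\mathrm{Vol}=\sum_\lambda n_\rho(\lambda)\,e(\lambda)\qquad\text{for every }\rho\in\mathcal D(S).\tag{A}$$
*For every finitely supported family of real numbers $(a_\lambda)$,*
$$\Big\|\sum_\lambda a_\lambda e(\lambda)\Big\|=v_3\max_\lambda|a_\lambda|.\tag{B}$$

Equality (A) holds in bounded cohomology itself, not merely modulo classes of seminorm zero. The following consequences are immediate.

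**Corollary.**

1. *Formula (1.1) holds for all distinct ending laminations, and so does $\omega(\lambda_1,\lambda_2)+\omega(\lambda_2,\lambda_3)=\omega(\lambda_1,\lambda_3)$.*
2. *For any $\rho_1,\dots,\rho_N\in\mathcal D(S)$,*
$$\Big\|\sum_i a_i\rho_i^*\mathrm{Vol}\Big\|=v_3\max_\lambda\Big|\sum_i a_in_{\rho_i}(\lambda)\Big|,$$
*and the combination vanishes if and only if this number is zero. In particular, two volume classes are at distance $0$, $v_3$ or $2v_3$.*
3. *In reduced bounded cohomology, the closed span of the volume classes is isometric to $c_0(\mathcal L(S))$, with standard basis $e(\lambda)/v_3$.*

Thus (A) removes the bounded geometry and no-parabolics hypotheses from the main theorems of [Fa2]. Formula (B) replaces $\epsilon_S$ by the sharp constant $v_3$ and supplies a matching upper bound, independent of the number of terms.

The main new step, Proposition 8, shows that the view of the *whole* orbit of $\Gamma$ from deep inside an end is determined, up to controlled distortion, by that end alone. The idea of cutting off the volume form and discarding compactly supported errors comes from [Fa2]. In place of the volume preserving maps used there, we use Thurston's smearing [Th], which Soma applied to degenerate ends [So2]. The link between isoperimetry and vanishing in Lemma 1 follows the idea of [KK].

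## 2. Conventions and quoted results

Write $\mathbb H=\mathbb H^3$ and $M=\mathbb H/\rho(\Gamma)$. Let $M_0$ be the complement of small open cusp neighbourhoods. All cusps have rank one. *Cusp coordinates* are upper half-space coordinates $(z,t)$ in which the horoball is $\{t\ge1\}$ and its stabilizer acts by real translations. We put $y=\operatorname{Im}z$.

We use the Thurston–Bonahon description of ends; see [Min, §2]. There is an orientation and marking preserving homeomorphism $M\cong\operatorname{int}S\times\mathbb R$. Each of the finitely many ends of $M_0$ is a top or a bottom end. It either has a neighbourhood missing the convex core, or is degenerate. A degenerate end has an ending lamination $\lambda\in\mathcal L(S)$, and no lamination occurs twice. It has closed *product neighbourhoods* $E\cong Y(\lambda)\times[0,\infty)$ with $E\cap\partial M_0=\partial Y(\lambda)\times[0,\infty)$. Conjugating $\rho$ by a reflection exchanges top and bottom.

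We rely on four known results.

**(F1) Realization** [Oh, NS]. *Each $\lambda\in\mathcal L(S)$ is the lamination of the only degenerate end of some $\rho\in\mathcal D(S)$. If $\lambda_1\ne\lambda_2$, and $Y(\lambda_1)$ and $Y(\lambda_2)$ share no boundary curve that is nonperipheral in $S$, then some $\rho\in\mathcal D(S)$ has a top end with lamination $\lambda_1$ and a bottom end with lamination $\lambda_2$.*

**(F2) The norm of one class** [So1, Theorem 1]. *If $\rho$ has a degenerate end, then $\|\rho^*\mathrm{Vol}\|=v_3$.*

**(F3) Cannon–Thurston maps** [Mj, DM]. *For $\rho\in\mathcal D(S)$, the orbit map extends continuously to $\Gamma\cup\partial\Gamma\to\mathbb H\cup\partial\mathbb H$.*

See [MO, §2.3] for the statement with accidental parabolics. If $\partial S\neq\emptyset$, one precomposes with Floyd's map [Fl] from $\partial\Gamma$ to the circle.

**(F4) The model of an end** [Min, BCM]. *If $\rho,\rho'\in\mathcal D(S)$ have top ends with the same ending lamination, there is a homeomorphism $\Phi:E\to E'$ between product neighbourhoods of these ends that preserves orientation and marking, is bi-Lipschitz for the path metrics, and carries $E\cap\partial M_0$ onto $E'\cap\partial M'_0$.*

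This is the single-end form of the Bilipschitz Model Theorem, and we recall how it is extracted. That theorem maps the model built from a hierarchy for the end invariants onto the augmented convex core. The map is a bi-Lipschitz homeomorphism preserving orientation, marking and cusps.

A hierarchy for $\rho$ contains a tight ray $(w_n)$ in the curve complex of $Y=Y(\lambda)$, converging to $\lambda$. A hierarchy for $\rho'$ is built by choosing, in each domain that arises, any tight geodesic between the prescribed markings. Suppose $Y$ arises with initial vertex $u$. The integers $d(u,w_n)-n$ are nonincreasing and bounded below, so some ray from $u$ shares a tail with $(w_n)$. Tightening finitely many terms [MM, proof of Lemma 4.5] preserves a common tail. Choose this ray.

A proper subdomain of $Y$ is disjoint from at most three consecutive $w_n$. When these lie far along the tail, whether the subdomain arises, and with which markings, is determined by the tail and the choices in intermediate domains. Inductively, make the same choices as for $\rho$. The two models of the end then have the same blocks and tubes, with finitely many exceptions. Composing the model maps gives $\Phi$.

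### Filled neighbourhoods and depth

Let $U\subset M$ be the union of $E$ and the vertical cusp rays over $E\cap\partial M_0$. We call it a *filled neighbourhood*, and write $\widetilde U$ for its full preimage in $\mathbb H$.

A *spine* is the union of a compact subset of $M$ and a slab $\{t\ge1,\ |y|\le R\}$ in each cusp. The frontier of $U$ lies in a spine. Define
$$\operatorname{dep}(x)=d(x,\mathbb H\setminus\widetilde U).$$
This function descends to $M$ and is proper on $E$. A sequence is *deep* if its depth tends to infinity. Two choices of $U$ for one end differ within a spine, and their depth functions differ by a bounded amount.

Extend the map in (F4) to the cusps by $(z,t)\mapsto(\Phi z,t)$. This gives $\Phi:U\to U'$ and an equivariant lift $\Phi:\widetilde U\to\widetilde U'$. For some $K$, both $\Phi$ and $\Phi^{-1}$ multiply lengths of paths, and hence depths, by at most $K$.

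Choose $o\in\mathbb H$ outside the horoballs and outside the sets $\widetilde U$ under consideration. Write $\phi(g)=\rho(g)o$, and fix a word metric $d_\Gamma$. Primes denote the corresponding objects for $\rho'$. Functions on $M$ are identified with invariant functions on $\mathbb H$. Constants $C$ may change from line to line.

## 3. Weighted volume classes

For $f\in L^\infty(M)$, let $c_f(x_0,\dots,x_3)$ be the signed integral of $f$ over the geodesic tetrahedron with these vertices. This is a $\Gamma$-invariant cocycle bounded by $v_3\|f\|_\infty$. Put
$$\Theta_\rho(f)=[c_f\circ\phi]\in H_b^3(\Gamma;\mathbb R).$$
The class does not depend on $o$, and $\Theta_\rho(1)=\rho^*\mathrm{Vol}$.

### Null weights

A *test function* is a compactly supported Lipschitz function $u$ on $M$. Call $f$ *null* if $|\int uf|\le C\|\nabla u\|_1$ for all test functions. Call $A\subset M$ *negligible* if $\int_A|u|\le C\|\nabla u\|_1$ for all test functions. Bounded functions supported on negligible sets are null.

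**Lemma 1.** *If $f$ is null, then $\Theta_\rho(f)=0$.*

*Proof.* Realize a finite chain $z\in C_3(\Gamma;\mathbb R)$ by straight simplices in $M$, and let $u_z$ be its signed multiplicity function. Triangles have area at most $\pi$. By Stokes' theorem, $u_z$ is a compactly supported function of total variation at most $\pi\|\partial z\|_1$. Smooth approximation gives
$$|c_f(z)|=\Big|\int u_zf\Big|\le C\pi\|\partial z\|_1 .$$
So $\partial z\mapsto c_f(z)$ is a well-defined bounded functional. Hahn–Banach extends it to a bounded primitive. ∎

**Lemma 2.** *Bounded neighbourhoods of spines are negligible. If $U_1,\dots,U_m$ are disjoint filled neighbourhoods of all the degenerate ends, then $M\setminus\bigcup U_i$ is negligible.*

*Proof.* **Compact sets.** The thick part of $M$ is connected, and it is noncompact because $M$ has infinite volume. For small $r$, a maximal $r$-separated subset of it therefore contains distinct points $z_0,z_1,\dots$ with $d(z_i,z_{i+1})\le2r$. The balls $B(z_i,3r)$ are embedded and have bounded overlap.

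Let $u_i$ be the mean of $u$ on $B(z_i,r)$. The Poincaré inequality gives $|u_i-u_{i+1}|\le C\int_{B(z_i,3r)}|\nabla u|$. Since $u_i=0$ eventually, $|u_0|\le C\|\nabla u\|_1$. Now apply the Poincaré inequality on a compact connected smooth domain containing $B(z_0,r)$ and the given compact set.

**Spines.** A bounded neighbourhood of a spine lies in the union of a compact set and cones $\{t\ge1,\ |y|\le Rt\}$ in the cusps. On such a cone take $X=-\chi(t)(y\partial_y+t\partial_t)$, where $\chi=0$ near $1$ and $\chi=1$ on $[2,\infty)$. This field is bounded, is tangent to the sides of the cone, and has divergence $1$ outside a compact set. Integrate $|u|\operatorname{div}X$ by parts and use the compact case.

**The complement of the ends.** Let $h$ be the distance to the convex hull of the limit set. It is the supremum of $0$ and the signed distances to half-spaces containing the hull. Each of these functions solves $\Delta w=2\tanh w$, so $\Delta h\ge2\tanh h$ as distributions. Since $|\nabla h|\le1$, testing against $|u|$ shows that $\{h\ge1\}\subset M$ is negligible.

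It remains to see that the convex core minus $\bigcup U_i$ lies in a spine, for then $\{h<1\}\setminus\bigcup U_i$ lies in a bounded neighbourhood of a spine. The part in $M_0$ is relatively compact. Consider the side $y\to+\infty$ of a cusp; the other side is similar. If it runs out a degenerate end, some $U_i$ contains $\{t\ge1,\ y\ge y_0\}$. Otherwise some $\{t=1,\ y\ge y_0\}$ misses the hull. Since $\infty$ is a limit point, every other limit point then has $y<y_0$, so the hull lies in $\{y\le y_0\}$. ∎

Consequently
$$\rho^*\mathrm{Vol}=\sum_{i=1}^m\Theta_\rho(1_{U_i}).\tag{3.1}$$
Each summand depends only on $\rho$ and the end. It is unchanged if $U_i$ is replaced by its subset of depth at least $D$.

### Smearing

Let $G$ be the full isometry group of $\mathbb H$. Normalize the invariant measure on $\rho(\Gamma)\backslash G$ so that each map $\gamma\mapsto\gamma a$, $a\in\mathbb H$, pushes it to the volume of $M$. Integrating along $[a,b]$ gives
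$$\int_{\rho(\Gamma)\backslash G}|u(\gamma a)-u(\gamma b)|\,d\gamma\le d(a,b)\,\|\nabla u\|_1.\tag{3.2}$$

**Lemma 3.** *If $\Theta_\rho(f)$ has a representative of supremum norm at most $v_3$, then*
$$\int uf\le\int u+C\|\nabla u\|_1\qquad\text{for all test functions }u\ge0 .$$

*Proof.* Choose an equivariant Borel map $j:\mathbb H\to\Gamma$. The prism formula shows that $c_f-c_f\circ\phi\circ j$ is the coboundary of a bounded invariant Borel cochain. Hence $c_f=c+\delta b$ on $\mathbb H$, with $b,c$ bounded, Borel and $\Gamma$-invariant, and $\|c\|_\infty\le v_3$.

Let $\sigma$ be a positively oriented compact regular tetrahedron centred at $o$. Let $\varepsilon:G\to\{\pm1\}$ be the orientation character. For a cochain $a$ put
$$I(a)=\int_{\rho(\Gamma)\backslash G}u(\gamma o)\,\varepsilon(\gamma)\,a(\gamma\sigma)\,d\gamma .$$
Clearly $|I(c)|\le v_3\int u$. Let $r_i$ be the reflection in the $i$th face of $\sigma$. Substituting $\gamma r_i$ for $\gamma$ in the $i$th term of $I(\delta b)$, averaging, and using (3.2), we get
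$$|I(\delta b)|\le\tfrac12\|b\|_\infty\sum_i d(o,r_io)\,\|\nabla u\|_1 .$$
Finally, $I(c_f)=\int_\sigma\int u(\gamma o)f(\gamma x)\,d\gamma\,dx$, so (3.2) gives
$$\Big|I(c_f)-\operatorname{vol}(\sigma)\int uf\Big|\le\|f\|_\infty\|\nabla u\|_1\int_\sigma d(o,x)\,dx .$$
Let $\sigma$ increase to a regular ideal tetrahedron. Then $\operatorname{vol}(\sigma)\to v_3$, while $d(o,r_io)$ and $\int_\sigma d(o,x)\,dx$ stay bounded. ∎

### A visual formula

Let $\mathbb B\subset\mathbb R^3$ be the Klein ball. Choose orientation preserving isometries $\kappa_x:\mathbb H\to\mathbb B$, Borel in $x$, with $\kappa_x(x)=0$ and $\kappa_{\rho(g)x}\circ\rho(g)=\kappa_x$. The *view from $x$* is the map
$$p_x:\Gamma\to\mathbb B,\qquad p_x(g)=\kappa_x\phi(g).$$
A Euclidean segment in $\{\tanh r\le|p|\le1\}$ has length at most $2/\cosh r$. So for convex $T\subset\mathbb H$,
$$\operatorname{diam}_{\rm Euc}\kappa_x(T)\le4e^{-d(x,T)}.\tag{3.3}$$

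Fix a smooth, nonnegative, rotation invariant $3$-form $\beta$ of integral $1$, supported in $\{|p|<1/4\}$. Let $W(p_0,\dots,p_3)$ be its integral over the affine simplex with these vertices. The density $k(x,\cdot)$ of $\kappa_x^*\beta$ depends only on the distance to $x$. Since geodesic simplices in $\mathbb B$ are affine,
$$\int_{\mathbb H}f(x)\,W(p_x\sigma)\,dx=c_{k*f}(\phi\sigma)\qquad(\sigma\in\Gamma^4).\tag{3.4}$$
By (3.2), $\|k*u-u\|_1\le C\|\nabla u\|_1$. As $k$ is symmetric, $k*f-f$ is null. Therefore **the cocycle (3.4) represents $\Theta_\rho(f)$**. It is bounded by $v_3\|f\|_\infty$.

For a triple in $\mathbb B$, let $\operatorname{sep}$ and $\operatorname{diam}$ be the least and the greatest of its three Euclidean distances. Put
$$\psi_\eta=\operatorname{sep}^{1/2}\cdot1_{\{\operatorname{diam}\ge\eta\}} .$$

**Lemma 4.** *For each triple $\tau$ in $\mathbb H$ there is a point $m$ with $\operatorname{sep}(\kappa_x\tau)\le Ce^{-d(x,m)}$ for all $x$. Moreover $\int_{\mathbb H}\psi_\eta(\kappa_x\tau)\,dx\le C(\eta)$. The constants are independent of $\tau$.*

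*Proof.* Take $m$ within distance $1$ of all three sides. By hyperbolicity, some side is at distance at least $d(x,m)-C$ from $x$. So (3.3) gives the first claim.

If $\operatorname{diam}(\kappa_x\tau)\ge\eta$, then by (3.3) the point $x$ is within $\log(4/\eta)$ of a side. The set of such $x$ with $d(x,m)\le n+1$ has volume at most $C(\eta)(n+1)$. The integral is therefore at most $C(\eta)\sum_{n\ge0}(n+1)e^{-n/2}$. ∎

## 4. The view from deep inside an end

Fix a filled neighbourhood $U$ and a component $V$ of $\widetilde U$. Its stabilizer $\Gamma_V$ is a conjugate of $\pi_1Y(\lambda)$. Let $P_1,\dots,P_k\le\Gamma_V$ represent the boundary components of $Y(\lambda)$. Each is the stabilizer of a horoball meeting $V$. Put $P_0=\{1\}$.

A *site* is a coset $s=gP_j$ with $g\in\Gamma$ and $0\le j\le k$. It is *inner* if $g\in\Gamma_V$. Using cusp coordinates for $P_j$, define
$$T^R_{P_0}=\overline B(o,R),\qquad T^R_{P_j}=\{t\ge1/R,\ |y|\le R\}\quad(j\geq1),\qquad T^R_{gP_j}=\rho(g)T^R_{P_j}.$$
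For an infinite site $gP_j$, we use the cusp coordinates of $P_j$ transported by $\rho(g)$.

The set $T_s^R$ is convex, contains $\phi(s)$ for large $R$, and lies within bounded distance of $\mathbb H\setminus\widetilde U$. So for fixed $R$ and a deep sequence $x_n$,
$$d(x_n,T_s^R)\to\infty\quad\text{and}\quad\operatorname{diam}_{\rm Euc}\kappa_{x_n}(T_s^R)\to0,\quad\text{uniformly in }s.\tag{4.1}$$

The next lemma is our only use of (F3). For singletons it is Mitra's criterion for Cannon–Thurston maps.

**Lemma 5.** *For each $R$ there is $C$ with the following property. Let $a,b\in\Gamma$ and let $s$ be a site. If $s$ is a singleton, suppose that $[\phi a,\phi b]$ meets $T_s^R$. If $s$ is infinite, suppose that $[\phi a,\phi b]$ meets each of $\{t\ge1/R\}$ and $\{|y|\le R\}$. Then every word geodesic from $a$ to $b$ passes within $C$ of $s$.*

*Proof.* Otherwise, after translating, there are a fixed $s=P_j$ and counterexamples $\ell_n$, from $a_n$ to $b_n$, with $d_\Gamma(\ell_n,s)\to\infty$.

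Suppose $j\ge1$. All orbit points have $t\le1$, so consecutive vertices of $\ell_n$ have images at bounded Euclidean distance. The function $y$ is monotone along hyperbolic geodesics, so the interval between $y(\phi a_n)$ and $y(\phi b_n)$ meets $[-R,R]$. Hence some vertex of $\ell_n$ has an image with bounded $y$. Translating by $P_j$, we may assume that this image stays in a bounded Euclidean set.

In either case $\ell_n$ leaves every finite set, so a subsequence converges to a single point of $\partial\Gamma$. By (F3), the sets $\phi(\ell_n)$ converge to a single point $\zeta\in\partial\mathbb H$. So do the segments $[\phi a_n,\phi b_n]$. If $j=0$, this contradicts the hypothesis. If $j\ge1$, then $\zeta\ne\infty$, so $t\to0$ uniformly on these segments, again a contradiction. ∎

Let $\Sigma^R$ be the locally finite union of the $T_s^R$ over inner sites. Fix $R$ so large that $\Sigma^R$ contains the frontier of $V$ and $\phi(s)\subset T_s^R$ for all $s$. For $x\in V\setminus\Sigma^R$ and $g\in\Gamma$, the segment $[x,\phi g]$ leaves $V$, so it has a first point $w$ in $\Sigma^R$. Choose an inner site $s$ with $w\in T_s^R$, and call it the *gate* of $(x,g)$.

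**Lemma 6.** *Let $x_n\in V$ be deep, suppose $p_{x_n}(g_n)\to a$, and let $s_n$ be the gate of $(x_n,g_n)$. Let $B_n\subset\Gamma$ be nonempty sets such that $p_{x_n}(B_n)$ converges to a single point $b\ne a$. Then*
$$d_\Gamma(g_n,B_n)-d_\Gamma(g_n,s_n)\to+\infty .$$

*Proof.* Both $a$ and $b$ lie on the unit sphere. Let $w_n$ be the first point of $[x_n,\phi g_n]$ in $\Sigma^R$. By (4.1), the sets $\kappa_{x_n}(T^R_{s_n})$ converge to $a$, and hence so do the sets $p_{x_n}(s_n)$. Since $\phi$ is Lipschitz, $d_\Gamma(s_n,B_n)\to\infty$.

Let $b_n\in B_n$ be nearest to $g_n$. It suffices to check the hypothesis of Lemma 5 for $b_n,g_n,s_n$ with a uniform constant, since then
$$d_\Gamma(g_n,B_n)\ge d_\Gamma(g_n,s_n)+d_\Gamma(s_n,B_n)-O(1).$$

Because $a\ne b$, the segment $[\phi b_n,\phi g_n]$ passes within bounded distance of $x_n$. By convexity of distance, it also passes within bounded distance of $w_n$. This settles the singleton case, and gives the condition on $t$ for infinite sites.

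For the condition on $y$, use the cusp coordinates of $s_n$. The point $\infty$ lies in the closure of $T^R_{s_n}$, so the angle at $x_n$ between $\infty$ and $\phi b_n$ is bounded below. Hence
$$|y(\phi b_n)-y(x_n)|\le C\,t(x_n).$$
Also $d(x_n,T^R_{s_n})\to\infty$ forces $t(x_n)=o(1+|y(x_n)|)$.

For large $n$ there are now three cases. If $|y(x_n)|\le R$, then $|y(\phi b_n)|\le R+1$. If $y(x_n)>R$, then $y(\phi b_n)>0$, while $y(\phi g_n)\le y(w_n)\le R$ by monotonicity. The case $y(x_n)<-R$ is symmetric. In every case $[\phi b_n,\phi g_n]$ meets $\{|y|\le R+1\}$. ∎

**Corollary 7.** *If $x_n\in V$ is deep and $d_\Gamma(g_n,b_n)\le d_\Gamma(g_n,\Gamma_V)+O(1)$, then $|p_{x_n}(g_n)-p_{x_n}(b_n)|\to0$.*

*Proof.* Otherwise pass to a subsequence with distinct limits and apply Lemma 6 to $B_n=\{b_n\}$. This contradicts the hypothesis, because gates are contained in $\Gamma_V$. ∎

Now let $\Phi:\widetilde U\to\widetilde U'$ be as in §2, and write $p'_x(g)=\kappa'_{\Phi x}\phi'(g)$. Let $\mathcal Q$ be the set of orientation preserving homeomorphisms of $\mathbb B$ that fix $0$ and are $K$-bi-Lipschitz for the hyperbolic metric. By the Morse lemma and Arzelà–Ascoli, they extend to a family of homeomorphisms of $\overline{\mathbb B}$ that is compact in the uniform topology. The family is closed under inversion.

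**Proposition 8.** *As $\operatorname{dep}(x)\to\infty$,*
$$\inf_{q\in\mathcal Q}\ \sup_{g\in\Gamma}\,|p'_x(g)-q(p_x(g))|\to0 .$$

*Proof.* By equivariance we may assume $x\in V$. Put $V'=\Phi V$, and use the same sites for both representations. We need two observations.

*(i) For each $R$ there is $R'$ with $\Phi(V\cap T_s^R)\subset T_s'^{R'}$ for all inner sites $s$.*

It suffices to take $s=P_j$. For $j=0$ use compactness. For $j\ge1$, the part with $t\le1$ is compact modulo $P_j$, and above it $\Phi$ preserves vertical rays.

*(ii) For large $R$, the map $\Phi$ takes geodesic segments in $V\setminus\Sigma^R$ to uniform quasigeodesics.*

By the local-to-global principle for quasigeodesics, it suffices to show that $\Phi$ is $K$-bi-Lipschitz on subsegments $\alpha$ of length at most a certain $L=L(K)$. For this it suffices that the convex hull of $\Phi\alpha$ lie in $V'$, where $\Phi^{-1}$ multiplies lengths by at most $K$.

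Suppose $\alpha$ contains a point outside the open horoballs. Depth is proper on $E$, so for large $R$ this point has depth greater than $K^2L$. The ball of radius $KL$ about its image then lies in $V'$ and contains $\Phi\alpha$.

Otherwise $\alpha$ lies in a half-horoball $\{t\ge1,\ \pm y\ge R\}$ of $V$. Since $\Phi$ is proper on the boundary annuli, for large $R$ the image lies in a convex half-horoball contained in $V'$. This proves (ii).

Fix $R$ so that (ii) holds for both $\Phi$ and $\Phi^{-1}$, and use it to define gates. Let $x_n\in V$ be deep. After passing to a subsequence, the maps $q_n=\kappa'_{\Phi x_n}\Phi\kappa_{x_n}^{-1}$ and their inverses converge locally uniformly to some $q\in\mathcal Q$ and to $q^{-1}$. It is enough to prove that $\sup_g|p'_{x_n}(g)-q(p_{x_n}(g))|\to0$.

If this fails, then along a further subsequence there are $g_n\in\Gamma$ with
$$p_{x_n}(g_n)\to a,\qquad p'_{x_n}(g_n)\to a'\ne q(a).$$
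Let $s_n$ be the gate of $(x_n,g_n)$ for $\rho$, with first point $w_n$. Let $s'_n$ be the gate of $(\Phi x_n,g_n)$ for $\rho'$.

The segments $\kappa_{x_n}[x_n,w_n]$ converge to the ray $[0,a)$. By (ii), their images under $q_n$ are uniform quasigeodesics, and they converge locally uniformly to $q[0,a)$. By the Morse lemma their endpoints converge to $q(a)$. Then (i) and (4.1) give $p'_{x_n}(s_n)\to q(a)\ne a'$. Symmetrically, $p_{x_n}(s'_n)\to q^{-1}(a')\ne a$.

Apply Lemma 6 to $\rho$ with $B_n=s'_n$, and to $\rho'$ with $B_n=s_n$. It says that $d_\Gamma(g_n,s'_n)-d_\Gamma(g_n,s_n)$ tends both to $+\infty$ and to $-\infty$. This is a contradiction. ∎

## 5. The class of an end depends only on its lamination

Keep the map $\Phi:U\to U'$. Let $J$ be its Jacobian on the interior of $U$, extended by zero to $M$.

**Proposition 9.** $\Theta_{\rho'}(1_{U'})=\Theta_\rho(J)$.

*Proof.* Let $A=\{1/2\le|p|\le1\}$. Choose finitely many smooth degree one maps $h_j:S^2\to S^2$ such that each $q|_{S^2}$, $q\in\mathcal Q$, is within $1/10$ of one of them. Choose smooth homotopies $h^t_j:A\to A$ from the identity to $p\mapsto h_j(p/|p|)$.

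We have $|p_x(g)|\ge\tanh\operatorname{dep}(x)$. So by Proposition 8 and equicontinuity, every sufficiently deep $x$ has an index $j$ with
$$|p'_x(g)-h^1_j(p_x(g))|\le1/2\qquad\text{for all }g\in\Gamma.$$
Take the least such $j$. This choice is Borel and $\Gamma$-invariant.

Follow $h^t_j(p_x(g))$, and then the straight segment to $p'_x(g)$. This gives paths $p^t_x(g)$, $0\le t\le1$, in $A$. Their speed is uniformly bounded, and
$$|p^t_x(g)-p^t_x(h)|\le C\,D_x(g,h),\qquad D_x(g,h):=|p_x(g)-p_x(h)|+|p'_x(g)-p'_x(h)|.$$

For $\tau=(g_0,g_1,g_2)$, let $b_x(\tau)$ be the integral of $\beta$ over the prism swept out by the affine triangles $p_x^t\tau$. With the appropriate orientation, Stokes' theorem gives
$$\delta b_x(\sigma)=W(p'_x\sigma)-W(p_x\sigma).\tag{5.1}$$
A triangle in the unit ball has area at most the length of its shortest side. A triangle with vertices in $A$ and diameter less than $1/4$ misses the support of $\beta$. Hence there are $C,\epsilon>0$, independent of $x$ and $\tau$, with
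$$|b_x(\tau)|\le C\min_{i\ne j}D_x(g_i,g_j),\qquad b_x(\tau)=0\ \text{ if }\ \max_{i,j}D_x(g_i,g_j)<\epsilon.\tag{5.2}$$

Call a pair $g,h$ *short* if $|p_x(g)-p_x(h)|<\eta$ or $|p'_x(g)-p'_x(h)|<\eta$. By Proposition 8 and equicontinuity, we can fix $\eta\in(0,1)$ and a large $D$ so that every short pair has $D_x(g,h)<\epsilon/2$ whenever $\operatorname{dep}(x)\ge D$.

Suppose $\operatorname{dep}(x)\ge D$ and $b_x(\tau)\ne0$. By (5.2) and the triangle inequality, at most one pair in $\tau$ is short. So both $p_x\tau$ and $p'_x\tau$ have diameter at least $\eta$. Let $g,h$ be the short pair, or any pair if none is short. In both triangles the other two sides have length at least $\eta$, and all sides have length at most $2$. Therefore
$$D_x(g,h)\le\tfrac2\eta\big(\operatorname{sep}(p_x\tau)+\operatorname{sep}(p'_x\tau)\big).$$
It follows that, whenever $\operatorname{dep}(x)\ge D$,
$$|b_x(\tau)|\le C\big(\psi_\eta(p_x\tau)+\psi_\eta(p'_x\tau)\big).$$

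Define the invariant cochain
$$b(\tau)=\int_{\{x\in\mathbb H:\ \operatorname{dep}(x)\ge D\}}J(x)\,b_x(\tau)\,dx .$$
It is bounded by Lemma 4: use $J\le K^3$ for the first term, and change variables by $\Phi$ in the second. By (5.1) and (3.4),
$$\Theta_{\rho'}(1_{\Phi\{\operatorname{dep}\ge D\}})-\Theta_\rho(J1_{\{\operatorname{dep}\ge D\}})=[\delta b]=0 .$$
The omitted parts of $U$ and $U'$ have bounded depth, so they are negligible by Lemma 2. ∎

**Theorem 10.** *If $U,U'$ are filled neighbourhoods of top ends of $\rho,\rho'\in\mathcal D(S)$ with the same ending lamination, then $\Theta_\rho(1_U)=\Theta_{\rho'}(1_{U'})$.*

*Proof.* We may take the neighbourhoods supplied by (F4). By Proposition 9, $\Theta_\rho(J)$ has a representative of supremum norm at most $v_3$. Lemma 3 gives
$$\int uJ\le\int u+C\|\nabla u\|_1\qquad(u\ge0).$$
The same holds on $M'$ for the Jacobian of $\Phi^{-1}$. If $u\ge0$ is supported in the interior of $U$, apply that inequality to $u\circ\Phi^{-1}$ and change variables. This gives
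$$\int u\le\int uJ+C\|\nabla u\|_1 .$$
Splitting into positive and negative parts, we get $|\int u(J-1)|\le C\|\nabla u\|_1$ for every test function supported in the interior of $U$.

Let $\chi=\min\{1,(\operatorname{dep}-1)_+\}$. Its gradient is supported on a negligible set, so $\|\nabla(\chi u)\|_1\le C\|\nabla u\|_1$ for every test function on $M$. Hence $\chi(J-1)$ is null. The function $(1_U-\chi)(J-1)$ is also null, since its support is negligible. Their sum is $J-1_U$. Lemma 1 and Proposition 9 finish the proof. ∎

## 6. Ends with different laminations

Say that a sequence of triples $\tau_n\in\Gamma^3$ *escapes into* a degenerate end if there is a deep sequence $x_n\in\widetilde U$ with $\liminf\operatorname{sep}(p_{x_n}\tau_n)>0$. This does not depend on $U$ or $o$, and is unchanged when $\rho$ is conjugated by a reflection. By Proposition 8 and equicontinuity, it depends only on the ending lamination.

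**Proposition 11.** *Let $U_1,U_2$ be filled neighbourhoods of ends of $\rho_1,\rho_2\in\mathcal D(S)$ with laminations $\lambda_1\ne\lambda_2$. No sequence of triples escapes into both ends.*

*Proof.* Suppose $\tau_n$ does, with deep sequences $x_n^i\in\widetilde U_i$. Put $Y_i=Y(\lambda_i)$.

**Step 1: $Y_1$ and $Y_2$ share no nonperipheral boundary curve.** Escape depends only on the lamination. So by (F1) we may assume that $\rho_1=\rho_2$ and $U_1\cap U_2=\emptyset$. By the first claim of Lemma 4, $d(x^1_n,x^2_n)$ is bounded. But $d(x^1_n,x^2_n)\ge\operatorname{dep}(x^1_n)\to\infty$, a contradiction.

**Step 2: the general case.** Give $S$ a hyperbolic metric with geodesic boundary, and identify $\Gamma$ with an orbit in $\widetilde S$. Let $\mu$ be the geodesic multicurve formed by the common nonperipheral boundary curves of $Y_1$ and $Y_2$. Call the components of $\widetilde S\setminus\widetilde\mu$ *pieces*.

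Each component $V$ of $\widetilde U_i$ corresponds to a lift of the interior of $Y_i$, and hence equivariantly to a piece $Z(V)$. Let $V^i_n$ be the component containing $x^i_n$. After passing to a subsequence, one of two cases holds for all $n$.

*Case (a): $Z(V^1_n)\ne Z(V^2_n)$.* A line $L_n\subset\widetilde\mu$ separates these pieces. Two entries $g_n,h_n$ of $\tau_n$ lie on the same closed side of $L_n$. Passing to a subsequence and exchanging indices if necessary, assume that this side does not contain $Z(V^1_n)$. Translate so that $V^1_n=V$ is fixed, and work with $\rho_1$.

Since $\mu\subset\partial Y_1$, the line $L_n$ is at uniformly bounded Hausdorff distance from a site $s_n$. The group $\Gamma_V$ lies in a bounded neighbourhood of $Z(V)$. So every word geodesic from $g_n$ or $h_n$ to $\Gamma_V$ passes within bounded distance of $s_n$.

By Corollary 7, the distances of $p_{x^1_n}(g_n)$ and $p_{x^1_n}(h_n)$ from $p_{x^1_n}(s_n)$ tend to zero. By (4.1), so does the diameter of $p_{x^1_n}(s_n)$. Thus $\operatorname{sep}(p_{x^1_n}\tau_n)\to0$, a contradiction.

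*Case (b): $Z(V^1_n)=Z(V^2_n)$.* Translate so that this piece is fixed. Its stabilizer is $H=\pi_1Z$, where $Z$ is the component of $S$ cut along $\mu$ that contains $Y_1$ and $Y_2$. For each $i$, the components $V^i_n$ are $H$-translates of a fixed component whose stabilizer lies in $H$.

Let $r:\Gamma\to H$ be a nearest point map for $d_\Gamma$. Corollary 7, translated by elements of $H$, shows that replacing $\tau_n$ by $r(\tau_n)$ changes its view from $x^i_n$ by $o(1)$, for both $i$.

The restrictions $\rho_i|_H$ belong to $\mathcal D(Z)$. In the corresponding cover, $U_i$ lifts isometrically to a filled neighbourhood of an end with lamination $\lambda_i$. So the triples $r(\tau_n)\in H^3$ escape into both lifted ends. But $Y_1$ and $Y_2$ share no boundary curve that is nonperipheral in $Z$. This contradicts Step 1 for the surface $Z$. ∎

## 7. Proof of the Main Theorem

**The decomposition.** Given $\lambda$, use (F1) to choose $\rho$ with a top end of lamination $\lambda$, and put $e(\lambda)=\Theta_\rho(1_U)$. By Theorem 10 this is independent of choices. Reflection changes the sign of volume, so a bottom end with lamination $\lambda$ contributes $-e(\lambda)$. Now (3.1) is (A).

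By (F1) and (A), each $e(\lambda)$ is itself the volume class of a representation with exactly one degenerate end. This proves uniqueness, and (F2) gives
$$\|e(\lambda)\|=v_3.\tag{7.1}$$

**The upper bound.** Let $\lambda_1,\dots,\lambda_N$ be distinct. Realize them by top ends of representations $\rho_i$, with depth functions $\operatorname{dep}_i$ and views $p^i_x$. Fix $\eta>0$.

By Proposition 11 there is $D\ge1$ such that, for each triple $\tau\in\Gamma^3$, at most one index $i$ admits a point $x$ with
$$\operatorname{dep}_i(x)\ge D\quad\text{and}\quad\operatorname{sep}(p^i_x\tau)\ge\eta.\tag{7.2}$$
By Lemmas 1 and 2 and (3.4), the cocycle
$$c_i(\sigma)=\int_{\{x\in\mathbb H:\ \operatorname{dep}_i(x)\ge D\}}W(p^i_x\sigma)\,dx$$
represents $e(\lambda_i)$, and $|c_i|\le v_3$.

Fix $\sigma\in\Gamma^4$ and one of its faces $\tau$. In this integral the vertices of $p^i_x\sigma$ have norm greater than $1/2$. So if the integrand is nonzero, some face has diameter at least $1/4$. Also $|W|$ is at most a constant times the shortest edge. Therefore
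$$|W(p^i_x\sigma)|\le C\operatorname{sep}(p^i_x\tau)^{1/2}\sum_{\tau'\text{ a face of }\sigma}\psi_{1/4}(p^i_x\tau').$$
By Lemma 4, $|c_i(\sigma)|\le C\sqrt\eta$ for every index $i$ that admits no point as in (7.2). Here $C$ is independent of $\eta$, $D$ and $\sigma$. Hence
$$\Big\|\sum_i a_ie(\lambda_i)\Big\|\le\big(v_3+CN\sqrt\eta\big)\max_i|a_i| .$$
Letting $\eta\to0$ gives the upper bound in (B).

**The lower bound.** Assume $|a_1|$ is maximal, and put $\alpha_\pm=a_1e(\lambda_1)\pm\sum_{i>1}a_ie(\lambda_i)$. By (7.1) and the upper bound for $\alpha_-$,
$$2v_3|a_1|=\|\alpha_++\alpha_-\|\le\|\alpha_+\|+v_3|a_1| .$$
So $\|\alpha_+\|\ge v_3|a_1|$, which completes the proof of (B). ∎
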